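# Straight-line flat embeddings of graphs in 3-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** An embedding of a graph in 3-space is *flat* if each circuit spans a disk whose interior misses the graph. We prove the following.

(i) Every flat embedding of a simple graph is ambient isotopic to one whose edges are straight line segments.

(ii) A simple graph has a straight-line linkless embedding if and only if it has no minor in the Petersen family. This proves a conjecture made by Sachs in 1983.

(iii) The embedding in (i) can be chosen so that no triangle of the graph is pierced by an edge. Hence every 2-dimensional simplicial complex with a linklessly embeddable 1-skeleton embeds linearly in $\mathbb R^3$.

## 1. Introduction

Graphs are finite, and simple except where a contraction creates loops or parallel edges. We work piecewise linearly in $S^3=\mathbb R^3\cup\{\infty\}$, and "isotopic" means ambient isotopic. A *panel* for a circuit of an embedded graph is a disk bounded by the circuit whose interior misses the graph. An embedding is *flat* if every circuit has a panel, and *linkless* if any two disjoint circuits have even linking number. The *Petersen family* consists of the seven graphs related to $K_6$ by $Y\Delta$- and $\Delta Y$-exchanges; one of them is $K_{3,3,1}$. Robertson, Seymour and Thomas [11, 12] proved the following.

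**(1.1)** *A graph has a flat embedding if and only if it has a linkless one, and if and only if it has no minor in the Petersen family.*

An embedding in $\mathbb R^3$ is *linear* if each edge is a straight segment. In analogy with Fáry's theorem for planar graphs, Sachs [13] conjectured that a simple graph with a linkless embedding has a linear one. We prove this.

**(1.2)** *For a simple graph $G$, the following are equivalent:*

*(i) $G$ has a linear flat embedding,*

*(ii) $G$ has a linkless embedding,*

*(iii) $G$ has no minor in the Petersen family.*

By (2.1) below, every link contained in a flat embedding is trivial. So the conjecture also holds when "linkless" has its knot-theoretic meaning.

More is true. Call a linear embedding *clean* if its vertices are in general position and the convex hull of each triangle of the graph misses every edge that has no end in the triangle. Our main result is the following, which with (1.1) implies (1.2).

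**(1.3)** *Every flat embedding of a simple graph is isotopic to a clean linear embedding.*

Here "flat" cannot be weakened to "linkless", as a knotted triangle shows. In a clean embedding the convex hulls of any two triangles meet in a common face or not at all, and so we obtain the next result. Its piecewise-linear version is due to Matoušek, Tancer and Wagner [8].

**(1.4)** *A finite 2-dimensional simplicial complex whose 1-skeleton has no minor in the Petersen family embeds linearly in $\mathbb R^3$.*

The closest earlier work is by Stanfield [15], who asserted that every flat embedding can be made linear. Naimi [9] has since exhibited a gap in that proof, and we know of no repair. Like Stanfield we contract an edge, apply induction, and split the new vertex. The difficulty, which is the subject of [9], is that the curve along which the vertex must be split may wind around the incident edges in a way that straight edges cannot follow. We use no result of [15]. Alexa [1] obtained straight-line embeddings for a class of linklessly embeddable tetrahedral meshes.

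We overcome the difficulty by strengthening the induction hypothesis: every plane through the vertex to be split must cut the graph into two connected parts. This condition is suggested by work on the Colin de Verdière parameter [4, 6, 14]. In Section 3 we show that it forces the splitting curve to be the straight one. In Section 4 we find an edge to contract. Section 5 treats 4-connected graphs, and Section 6 the rest.

## 2. Sums

A *cut* is a set of vertices whose deletion leaves a disconnected graph. A component of $G-Z$ is *full* if it is adjacent to every vertex of $Z$. An embedding of a graph induces embeddings of its minors, and these are flat if it is. We need a lemma of Böhme [2].

**(2.1)** *In a flat embedding, circuits whose pairwise intersections are connected or empty have panels with pairwise disjoint interiors.*

The next facts are in [11, 12]; part (ii) comes from Mason [7] and Wu [18].

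**(2.2)** *(i) An embedding is flat if and only if the complement of every subgraph has free fundamental group.*

*(ii) A flat embedding of a planar graph is isotopic to any given drawing of it in a plane.*

*(iii) Two flat embeddings of a 4-connected graph are isotopic, possibly after one is reflected.*

*(iv) $K_5$ has exactly two flat embeddings up to isotopy, and they are mirror images.*

Let $c$ be a vertex of an embedded graph with neighbor set $Z$, where $|Z|\le3$. A *ball around* $c$ is a regular neighborhood of the star of $c$, pinched at $Z$. Thus it has $Z$ on its boundary and meets the graph in the cone from $c$ over $Z$. Suppose a second embedded graph has a vertex $o$ with neighbor set $Z$. Remove the interiors of balls around $c$ and $o$, and glue what remains, matching $Z$ and respecting orientations. The result is the *sum* of the two embeddings (compare [17]). It is well defined up to isotopy, because an orientation-preserving homeomorphism of a sphere that fixes $|Z|\le3$ points is isotopic to the identity relative to them.

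**(2.3)** *(i) A sum of flat embeddings is flat.*

*Let $\phi$ be a flat embedding of $G$, let $|Z|\le3$, and let $C,C'$ be distinct full components of $G-Z$.*

*(ii) $\phi$ is the sum of two embeddings. The first is obtained by contracting $C$ to a vertex $c$ and simplifying. The second consists of $C$, its edges to $Z$, and the star obtained by contracting $C'$ to a vertex $o$.*

*(iii) $\phi$ extends to a flat embedding of the graph obtained from $G$ by making $Z$ a clique.*

*Proof.* (i) A circuit lying in one summand has a panel there, and the ball can be taken thin enough to miss its interior. Any other circuit consists of two paths, one in each summand, with common ends $z,z'\in Z$. Close these paths through $c$ and $o$, and take panels. Each panel can be made to meet the gluing sphere in an arc from $z$ to $z'$. Such an arc is unique up to isotopy relative to $Z$, so the panels can be glued.

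(ii) Contract a spanning tree of $C$ to $c$, and choose an edge $e_z$ from $c$ to each $z\in Z$. Apply (2.1) to the loops at $c$ and to the 2-circuits formed by each $e_z$ with the edges parallel to it. Sliding across the panels moves all these edges into a ball around $c$. The stars of $c$ and $o$ form a flat planar graph. By (2.2)(ii), the complementary ball is a ball around $o$.

(iii) By (i) and (ii) it suffices to add a missing edge $zz'$ in the first summand. Draw it alongside the path $zcz'$, and consider a subgraph containing it. If the subgraph contains both $cz$ and $cz'$, the new edge merely adds a free factor to the group of the complement. If it contains only $cz$, slide the new edge along $cz$ until it becomes $cz'$. If it contains neither, discard $c$ and move the new edge onto $zcz'$. In each case the group is free, and (2.2)(i) applies. ∎

**(2.4)** *Let $Z$ be a triangle of an embedded graph $G$ such that $G-Z$ is connected and full. Any two panels for $Z$ are isotopic by an isotopy fixing the graph.*

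*Proof.* We may assume that the interiors of the panels $\Delta,\Delta'$ meet transversally, in circles and in arcs with ends at vertices of $Z$. Take a circle or loop innermost in $\Delta'$. If there is none, take an arc nearest in $\Delta'$ to the edge joining its ends, together with that edge. This curve bounds disks in $\Delta$ and $\Delta'$ whose union is a sphere. The sphere meets the graph in at most a vertex or an edge, and the rest of the graph and of $\Delta$ lies on one side. Pushing $\Delta$ across the other side reduces the intersection. When no intersection remains, $\Delta\cup\Delta'$ bounds a ball whose interior misses the graph. ∎

**(2.5)** *Let $\phi$ be a flat embedding of $G$, and let $Z$ be a triangle such that the components $C_0,\dots,C_k$ of $G-Z$ are all full. Put $G_i=G[C_i\cup Z]$, and let $\Delta$ be any panel for $Z$ in $\phi|G_0$. Up to isotopy, $\phi$ arises from $\phi|G_0$ as follows.*

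*Draw stars with centers $c_1,\dots,c_k$ and leaves $Z$ in parallel copies of $\Delta$, in a suitable order. At each $c_i$, take the sum with the embedding obtained from $\phi|G_i$ by drawing a star in a panel for $Z$ and deleting the edges of $Z$.*

*Proof.* Use (2.3)(ii) to contract $C_1,\dots,C_k$ to stars. By (2.1), the triangles containing the $c_i$ have panels with disjoint interiors. These form $k$ disks bounded by $Z$, the $i$th containing the $i$th star. The disks are parallel, because $C_0$ lies in just one of the regions between them. By (2.4) they may be taken parallel to $\Delta$. The same argument puts the star of $o$ in each summand in a panel for $Z$, which is unique by (2.4). ∎

There is a simpler statement when $Z$ is a clique of size at most two and $C_1$ is one of at least two full components. Put $G_0=G-C_1$ and $G_1=G[C_1\cup Z]$. The star of $c_1$ is then a point, a pendant edge, or a path alongside the edge $Z$, and the same holds for $o$. So $\phi$ is determined by $\phi|G_0$ and $\phi|G_1$. We regard this as part of (2.5).

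Let $T$ be a triangle of $G$. A *model* is a pair $(A,B)$ of disjoint connected sets of vertices outside $T$, adjacent to each other and each adjacent to every vertex of $T$. Contracting $A$ and $B$ turns a flat embedding of $G$ into a flat embedding of a labeled $K_5$. Since parallel edges span a panel, the result does not depend on the spanning trees and connecting edges used. Two models are *equivalent* if they give isotopic embeddings of $K_5$. In particular, enlarging $A$ and $B$ yields an equivalent model.

## 3. Uncontraction

We begin with curves on a sphere. Let $X,Y$ be finite subsets of the unit sphere, possibly overlapping, and let $d$ be the north pole. Assume:

$(*)$ $d$ is interior to the cone spanned by $X$, and $-d$ is interior to the cone spanned by $Y$. No point of $X\cup Y$ is a pole, and no two have the same longitude.

Replace each point of $X\cap Y$ by two arbitrarily close *twins*, the northern one belonging to $X$ and the southern one to $Y$. The resulting points are *punctures*, and isotopies of curves are to avoid them. Let $\beta$ be a curve that crosses each meridian once, passing south of $X$ and north of $Y$.

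**(3.1)** *Assume $(*)$, and let $\alpha$ be a simple closed curve separating $X$ from $Y$. Suppose that for every great circle $\gamma$ missing $X\cup Y$, some curve isotopic to $\alpha$ meets $\gamma$ at most twice. Then $\alpha$ is isotopic to $\beta$, up to twisting twins about each other.*

*Proof.* Choose great circles $\gamma_1,\dots,\gamma_n$ through the poles, one between each two consecutive longitudes of $X\cup Y$ taken modulo $\pi$. Isotope $\alpha$ to miss the poles and to have as few crossings with these circles as possible. The poles divide each $\gamma_i$ into two halves.

Suppose that $\alpha$ meets both halves of $\gamma_i$. We claim that it meets each half once. If not, the bigon criterion [3] gives a puncture-free disk bounded by an arc of $\alpha$ and an arc of $\gamma_i$, the latter having no crossing in its interior. This arc of $\gamma_i$ contains at most one pole. Hence any other $\gamma_j$ that enters the disk through it must leave through $\alpha$. Pushing $\alpha$ across the disk therefore reduces the number of crossings, a contradiction.

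Some $\gamma_i$ does have both halves met. For if $\alpha$ misses a half $\mu$, it bounds a disk that misses $\mu$ and contains $X$ or $Y$. Measured from $\mu$, the longitudes of that set span more than $\pi$, by $(*)$. The circle following the least of these longitudes then has both halves meeting $\alpha$.

Thus $\alpha$ crosses some half exactly once, and so separates the poles. Consequently it meets every half, and meets each once. Each lune between consecutive halves contains at most one puncture or pair of twins. So, up to twisting twins, $\alpha$ is either $\beta$ or the curve $\beta'$ that passes north of $X$ and south of $Y$.

It remains to exclude $\beta'$. Scale each point of $X\cup Y$ to the form $(e,z)$, where $e$ is a horizontal unit vector and $z$ is the height. Choose $w\in\mathbb R^2$ to minimize
$$\max_X\,(z-w\cdot e)+\max_Y\,(w\cdot e-z).$$
By $(*)$ both terms are positive and tend to infinity with $|w|$. At the minimum, the vectors $e$ attaining the first maximum and those attaining the second have intersecting convex hulls. These two sets of unit vectors are disjoint, since $z-w\cdot e$ has opposite signs on them. Hence there are $x_1,x_2\in X$ above the great circle $z=w\cdot e$, and $y_1,y_2\in Y$ below it, whose longitudes occur in the cyclic order $x_1,y_1,x_2,y_2$.

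Perturb this circle to a circle $\gamma$ missing $X\cup Y$, and forget all other punctures. Now $\alpha$ and $\gamma$ split the four punctures in the same way and can be made to cross at most twice, so they are isotopic. Also $\gamma$ is isotopic to $\beta$. But $\beta$ and $\beta'$ are not isotopic in this four-punctured sphere: they surround arcs from $x_1$ to $x_2$ whose union separates $y_1$ from $y_2$. ∎

Now let $bh$ be an edge of a graph $K$, and let $L$ be the simple graph obtained by contracting it to a vertex $v$. Let $X$ be the set of neighbors of $h$ other than $b$, and $Y$ the set of neighbors of $b$ other than $h$.

**(3.2)** *Let $\phi$ be a flat embedding of $K$, and let $\psi_0$ be a linear embedding of $L$ isotopic to the one induced by $\phi$, with $v$ at the origin. Suppose that for every plane through $v$ containing no other vertex, the vertices on each side induce a connected subgraph. Suppose also that $d$ and the directions of $X$ and $Y$ satisfy $(*)$.*

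*Put $b$ at the origin, $h$ at $\varepsilon d$, and the other vertices near their positions in $\psi_0$. If $\varepsilon>0$ and the displacements are small enough, the result is a linear embedding isotopic to $\phi$.*

*Proof.* By (2.1), the pairs of parallel edges in the contraction of $\phi$ span disjoint panels, so we may assume that the edges of each pair run side by side. Thus we may assume that, outside a small ball $O$ about $v$, the embedding $\phi$ is $\psi_0$ with the edges to $X\cap Y$ doubled. Here $O$ is a regular neighborhood of $bh$. It is cut into neighborhoods of $b$ and $h$ by a disk crossing $bh$ once. The boundary $\alpha\subset\partial O$ of this disk separates $X$ from $Y$, and it determines $\phi$. Twisting twins has no effect, since the twist can be undone at their common end.

In the linear placement, each other edge at $b$ or $h$ lies in a half-plane bounded by the line $bh$, and only twins share a half-plane. So the placement is an embedding. Its disk is the cone over $\beta$ from the midpoint of $bh$. It therefore suffices to check the hypothesis of (3.1).

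Let a plane $\Pi$ through $v$, containing no other vertex, meet $\partial O$ in $\gamma$. Take spanning trees of the two sides of $\Pi$, and let $\Gamma$ consist of these trees and all edges at $b$ and $h$. Let $E=S^3\setminus(\operatorname{int}O\cup\Gamma)$.

Contracting the trees turns $\Gamma$ into a flat planar graph on four vertices. By (2.2)(ii) we can draw it in a plane, with the two trees on opposite sides of the line $bh$. The perpendicular plane through that line gives a simple closed curve $\gamma'\subset\partial O$ with three properties: it meets $\alpha$ twice, it splits the punctures as $\gamma$ does, and it is null-homotopic in $E$. We show that $\gamma'$ is isotopic to $\gamma$.

The disk $(\Pi\cup\{\infty\})\setminus\operatorname{int}O$ cuts $E$ into parts $E_1,E_2$, so $\pi_1(E)=\pi_1(E_1)*\pi_1(E_2)$. Isotope $\gamma'$ to meet $\gamma$ minimally. Each arc of $\gamma'$ in a hemisphere then separates two punctures of that hemisphere. Closed up in the disk, the arc links the circuit formed by the two corresponding edges and the tree, and so is nontrivial in $\pi_1(E_i)$. If $\gamma'$ met $\gamma$, it would thus be a cyclically reduced word of length at least two, which is impossible. So the curves are disjoint. Since they split the punctures alike, they are isotopic. ∎

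## 4. Finding an edge to contract

We use the tripod theorem of Robertson and Seymour [10], in the following form.

**(4.1)** *Let $Z$ be a triangle of a 3-connected graph that has no planar drawing with $Z$ bounding a face. Then there are disjoint connected sets $P,Q$ outside $Z$ such that $P\cup Q$ has exactly three neighbors, each adjacent to both $P$ and $Q$.*

*Proof.* The theorem of [10] provides disjoint connected sets $P,Q$ and three disjoint paths, possibly trivial, that avoid $P\cup Q$, start at vertices adjacent to both $P$ and $Q$, and end in $Z$. Choose the paths shortest, and then $P\cup Q$ maximal. Every neighbor $w$ of $P\cup Q$ lies on one of the paths. If $w$ is not a first vertex, and is adjacent to $P$ say, then moving the part of the path before $w$ into $Q$ shortens the path. ∎

Throughout this section $K$ is a 4-connected nonplanar graph with a flat embedding, $T$ is a clique of two or three vertices, and $b\notin T$. Let $N$ be the set of neighbors of $b$, and let $H=K-b$, which is 3-connected. For $D\subseteq V(H)$, let $\partial D$ be the set of vertices of $H$ outside $D$ adjacent to $D$. For $h\in N\setminus T$, let $L$ and $v$ be as in Section 3. Then $L$ is 3-connected, and each of its 3-cuts contains $v$.

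A *pocket* of $L$ is a set $F$ of vertices with exactly three neighbors $v,p,q$, called its *corners*, such that $L[F\cup\{v,p,q\}]$ together with the triangle $vpq$ has a planar drawing in which that triangle bounds a face. A pocket is connected, since faces of a 3-connected plane graph are nonseparating.

An *obstacle* for $h$ is a set $D\subseteq V(H)\setminus T$ with $\partial D=\{h,a,a'\}$ of size three, which is the disjoint union of two connected sets $P,Q$, each adjacent to $a$, to $a'$, and to at least one of $b,h$.

**(4.2)** *(i) Let $D\subseteq V(H)\setminus T$ be nonempty. Then $|\partial D|\ge3$, unless $|T|=2$ and $D=V(H)\setminus T$. If $|\partial D|\le3$, then $D$ meets $N$.*

*(ii) If $F\subseteq V(H)\setminus(T\cup\{h\})$ has exactly three neighbors in $L$, one of them $v$, and includes no obstacle for $h$, then $F$ is a pocket.*

*(iii) The parts of an obstacle $D$ can be named so that $P$ meets $N$ and $Q$ is adjacent to every vertex of $\partial D$.*

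*Proof.* Part (i) follows from the connectivity of $H$ and $K$. For (ii), apply (4.1) to $F$ and the triangle on its neighbors. Since $K$ is 4-connected, $v$ is one of the three neighbors of $P\cup Q$, so $P\cup Q$ would be an obstacle. For (iii), use (i) if both parts are adjacent to $h$. Otherwise the part not adjacent to $h$ is adjacent to $b$. ∎

**(4.3)** *Let $D=P\cup Q$ be an obstacle as in (4.2)(iii), let $h'\in P\cap N$, and let $D'$ be an obstacle for $h'$ with $|D'|\ge|D|$. Then $|T|=2$ and $D\cup D'=V(H)\setminus T$.*

*Proof.* Suppose not. Put $i=|D\cap\partial D'|\ge1$, $j=|D'\cap\partial D|$ and $m=|\partial D\cap\partial D'|$. Then $3\le|\partial(D\cup D')|=6-i-j-m$, so $i+j+m\le3$.

If $j<i$, the set $D'\setminus(D\cup\partial D)$ has at most $j+3-i\le2$ neighbors and is therefore empty. This gives $|D'|=|D\cap D'|+j<|D|$, a contradiction. Hence $j\ge i=1$.

Now $Q$ misses $\partial D'$ and is adjacent to a vertex of $D'\cap\partial D$, so $Q\subseteq D'$. But then $\partial D\subseteq D'\cup\partial D'$, that is, $j+m=3$, a contradiction. ∎

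**(4.4)** *Let $|T|=3$, and let $(A,B)$ be a model with $b\in B$. Then one of the following holds:*

*(a) $B=\{b\}$, and $H$ is planar with no separating triangle;*

*(b) some $h\in N\setminus T$ has no obstacle, and some model $(A',B')$ equivalent to $(A,B)$ has $b,h\in B'$.*

*Proof.* Call $h\in N\setminus T$ *admissible* if $b,h\in B'$ for some equivalent model $(A',B')$.

Suppose first that no vertex is admissible. Then $B=\{b\}$. Every component of $H-T$ meets $N$, and one not containing $A$ could be added to $B$. So we may take $A=V(H)\setminus T$.

There is no connected set $P\subseteq A$ meeting $N$ such that $A\setminus P$ is connected and adjacent to all of $T$. For otherwise $(A\setminus P,P\cup\{b\})$ would be an equivalent model, since both models can use a path through $P$ for the edge between their two sets. But if $H$ has no planar drawing with $T$ bounding a face, then (4.1) and (4.2)(i) supply such a set $P$, since paths through $P$ can be rerouted through $Q$. If $H$ has a separating triangle, a component cut off by it and disjoint from $T$ is such a set. So (a) holds.

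Now suppose that admissible vertices exist and that all have obstacles. Choose an admissible $h$ and an obstacle $D=P\cup Q$ for it with $|D|$ minimum, named as in (4.2)(iii). We may assume $b,h\in B$. By (4.3), it suffices to show that every vertex of $P\cap N$ is admissible.

If $A$ misses $D$, use the model $(A,B\cup D)$. Otherwise $A$ contains $a$ or $a'$, because $A$ is adjacent to all of $T$ and so is not contained in $D$. Then
$$\bigl((A\setminus D)\cup Q,\ (B\setminus D)\cup P\bigr)$$
is a model. To see that it is equivalent to $(A,B)$, contract $bh$ and add the triangle $vaa'$ by (2.3)(iii). In the resulting flat embedding, $(A\setminus D,B\setminus D)$ is a model contained in both. ∎

**(4.5)** *Let $|T|=2$. Then either $H$ is planar with no separating triangle, or there is $h\in N\setminus T$ such that $L$ is nonplanar and some smallest obstacle $D$ for $h$ is connected and satisfies one of the following:*

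*(a) $D=V(H)\setminus(T\cup\{h\})$;*

*(b) $T=\{t,t'\}$ and $\partial D=\{h,a,t'\}$; the set $F_0=V(H)\setminus(D\cup\partial D)$ contains $t$; the only neighbor of $t'$ in $F_0\cup\{a\}$ is $t$; and $F_0\setminus\{t\}$ is empty or is a pocket with corners $v,a,t$.*

*Proof.* Let $T=\{t_1,t_2\}$, and now call $h\in N\setminus T$ *admissible* if its graph $L$ is nonplanar. If $H$ is nonplanar, every vertex of $N\setminus T$ is admissible. If $H$ has a separating triangle, then all components it cuts off meet $N$. For $h\in N$ in a component disjoint from $T$, the graph $L$ has a $K_5$ minor. So we may assume that an admissible vertex exists. By (4.2)(ii), each admissible vertex has an obstacle.

If a smallest obstacle for an admissible vertex satisfies (a), it is connected. For otherwise its two parts are pockets with corners $v,t_1,t_2$, and $L$ is planar. So it is enough to reach (a), or to reach (b) with a connected obstacle.

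Choose an admissible $h$ and an obstacle $D=P\cup Q$ for it with $|D|$ minimum, named as in (4.2)(iii). We may assume that (a) fails, so $H-\partial D$ has a component $E$ outside $D$. Let $h'\in P\cap N$. The sets $P\cup\{b\}$, $Q$, $E$ and the three vertices of $\partial D$ give a $K_{3,3}$ minor, so $h'$ is admissible. Let $D'$ be a smallest obstacle for $h'$. By (4.3), $D\cup D'=V(H)\setminus T$.

Suppose $T\subseteq\partial D$. Choose $h'\in P\cap N$ so that the component of $H-T-h'$ containing $Q$ is largest. Any other component would lie in $P$ and meet $N$, giving a better choice. So $H-T-h'$ is connected. Since $E\subseteq D'$ is adjacent to $t_1$ and $t_2$, we have $\partial D'=T\cup\{h'\}$. Thus $D'$ satisfies (a).

We may therefore assume $t_1\notin\partial D$, and so $t_1\in\partial D'$. The set $R=V(H)\setminus(T\cup D'\cup\partial D')$ lies in $D$, and $\partial R\subseteq(\partial D'\cup\{t_2\})\setminus\{t_1\}$. If $t_2\in\partial D'$, then $R$ is empty by (4.2)(i), and $D'$ satisfies (a). Otherwise $\partial D'=\{h',z,t_1\}$ with $z\in D$. Since $|R|<|D'|$, the set $R$ is empty or is a pocket for $h'$. So $D'$ satisfies (b) with $t=t_2$, and we are done unless $D'$ is disconnected.

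Assume that it is. As $t_2\notin\partial D'$, we have $\partial D=\{h,a,t_2\}$. Each of the two components of $D'$ contains a neighbor of $t_1$, which is outside $D$, and is adjacent to $h'\in D$. So one component contains $h$ and the other contains $a$. The part of either component outside $D\cup\partial D$ has at most two neighbors, and so is empty. Hence $D$ satisfies (b) with $F_0=\{t_1\}$, and we are done unless $D$ is also disconnected.

In that case the same argument shows that one component of $D$ contains $h'$, the other contains $z$, and $R$ is empty. The intersection of a component of $D$ with a component of $D'$ has at most two neighbors, and so is empty. Thus $H=K_{3,3}$, with parts $\{t_1,h',z\}$ and $\{t_2,h,a\}$. Since $K$ is 4-connected, $K=K_{3,3,1}$, contrary to (1.1). ∎

Suppose that $h$ is as in (4.4)(b) or (4.5). Call a nonempty set with exactly three neighbors in $L$, one of them $v$, a *candidate* if it lies in $V(H)\setminus(T\cup\{h\})$ when $|T|=3$, or is a proper subset of $D$ when $|T|=2$. By (4.2)(ii), candidates are pockets.

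Let $\mathcal F$ consist of the maximal candidates, together with $F_0$ in case (4.5)(b). The set $F_0$ is also a pocket, with corners $v,a,t'$. Let $K'$ be obtained from $L$ by deleting each member of $\mathcal F$ and adding the triangle on its corners. Put $T'=\{a,t'\}$ in case (4.5)(b), and $T'=T$ otherwise.

**(4.6)** *The members of $\mathcal F$ are pairwise disjoint and nonadjacent, and have distinct sets of corners. The graph $K'$ is 4-connected and nonplanar. If $|T|=3$, the model in (4.4)(b) restricts to a model of $K'$.*

*Proof.* Suppose that two distinct maximal candidates $F,F'$ meet, are adjacent, or have the same corners. Then $F\cup F'$ has at most two neighbors in $H-h$; when they meet, this follows from submodularity of the number of neighbors. So $F\cup F'$ is a candidate, which is impossible, or else $|T|=2$ and $F\cup F'=D$.

In the latter case write $\partial D=\{h,a,a'\}$. As $D$ is connected, $F$ and $F'$ each have a corner in $D$. So we may assume that $F$ has corners $v,a,p$ with $p\in D$, and that $a$ is not a corner of $F'$. Then every path from $a$ to $a'$ through $D$ contains $p$, although there is one through $P$ and one through $Q$. This proves the first assertion for candidates. The set $F_0$ is not adjacent to $D$, and no candidate has its corners, because $D$ is connected.

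A cut of $K'$ of size at most three is also a cut of $L$, so it has size three and contains $v$. Take a component it leaves that misses $T'$, and add the members of $\mathcal F$ adjacent to it. The result is not a candidate, so it must be $D$. But then the supposed cut leaves only one component. So $K'$ has no such cut.

If $|T|=3$, neither set of the model lies within a pocket, and paths through pockets can be replaced by edges of the new triangles. So the model restricts to $K'$, which is therefore nonplanar. If $|T|=2$ and $K'$ were planar, all its triangles would bound faces. Inserting the pockets would make $L$ planar, a contradiction. ∎

## 5. Four-connected graphs

In a linear embedding we identify vertices with their positions. A clique is *exposed* if it lies in a plane that has all other vertices strictly on one side. A vertex $b$ is *central* if the following holds for every plane through $b$: the vertices strictly on either side induce a non-null connected subgraph that is adjacent to every vertex on the plane. Being clean, exposed or central is preserved by small perturbations; for the last, use compactness of the set of planes.

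Let $T$ be an exposed triangle. A model $(A,B)$ is *standard* if its $K_5$ is isotopic to the following linear one: $T$ is in its given position, $A$ is a point on the same side of $T$ as the rest of the graph, and $B$ is inside the tetrahedron spanned by $T$ and $A$. This property is invariant under all affine maps. The linear $K_5$ just described is the 1-skeleton of the boundary of a 4-simplex, so interchanging the labels $A$ and $B$ amounts to a reflection. By (2.2)(iv), it changes the isotopy class.

We obtain general position by an argument of Linial, Lovász and Wigderson [5].

**(5.1)** *Fix a set $S$ of vertices of a connected graph in general position. Require each other vertex to be an affine combination, with given weights, of its neighbors and possibly some further vertices. If four vertices are joined to $S$ by disjoint paths, then for almost all weights the solution is unique and these four vertices are affinely independent.*

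*Proof.* Their determinant is a rational function of the weights. Extend the paths to a forest rooted in $S$, and give each vertex outside $S$ weight 1 on its parent. The solution is then unique and the determinant is nonzero. ∎

**(5.2)** *Let $K$ be a 4-connected nonplanar graph with a flat embedding $\phi$. Let $T$ be a clique of two or three vertices, and let $b\notin T$. If $|T|=3$, let $(A,B)$ be a model with $b\in B$. Then $K$ has a clean linear flat embedding in which $T$ is exposed, $b$ is central, and, if $|T|=3$, $(A,B)$ is standard.*

*Proof.* We use induction on $|V(K)|$, and the notation of Section 4.

**The planar case.** Suppose that $H$ is planar with no separating triangle, and that $B=\{b\}$ if $|T|=3$. By Steinitz's theorem, realize $H$ as the graph of a convex polytope. Then $T$ is an edge or a facet. Since $K$ is nonplanar, $N$ does not lie in a facet, so its barycenter is an interior point. Put $b$ there.

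This embedding is flat. A circuit missing $b$ has a panel outside the polytope. For a circuit through $b$, cone the rest of the circuit to $b$ and push the cone off the other edges at $b$. The model is standard, because its $K_4$ lies on the boundary of the polytope and $b$ is inside.

Every triangle is a facet or the cone over an edge, and so misses the edges disjoint from it. For every plane through an interior point, the vertices of a polytope on either side induce a connected graph adjacent to all its vertices on the plane. Now perturb into general position, keeping $b$ inside the convex hull of $N$. As $|N|\ge4$, the vertex $b$ has neighbors on both sides of every plane through it. The resulting embedding is as required.

In the remaining cases take $h$, $\mathcal F$, $K'$ and $T'$ as in (4.6), and put $J=K'-v$. By (2.3)(iii), the embedding of $L$ induced by $\phi$ extends flatly to the triangles on the corners of the pockets. So $K'$ has a flat embedding. Apply induction to $K'$, $T'$, $v$ and the restricted model, obtaining an embedding $\psi'$ with $v$ at the origin. By (2.2)(iii), after reflecting $\phi$ if necessary, $\psi'$ is isotopic to the embedding of $K'$ coming from $\phi$.

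**Drawing $L$.** By Tutte's theorem [16], draw each pocket with straight edges inside the triangle spanned by its corners, so that each of its vertices is a convex combination of its neighbors with positive weights. In drawing $F_0$, treat $t$ as adjacent to $v$ and $a$. These triangles are panels with disjoint interiors, since $\psi'$ is clean. So by (2.5) and (2.2)(ii), applied to one pocket at a time, we obtain an embedding of $L$ isotopic to the one induced by $\phi$. We adjust it in three ways.

First, since $v$ is central in $K'$, we have $\sum\lambda_w w=0$ over the neighbors $w$ of $v$ in $K'$, with all $\lambda_w>0$. Divide each $\lambda_w$ into positive shares among the pockets with corner $w$ and the edge $vw$, if that edge belongs to $L$. A pocket with corners $v,p,q$ thereby receives a vector $\lambda'p+\lambda''q$. Apply a projective map of its triangle, fixing the corners, so that some positive combination of all the neighbors of $v$ in the pocket equals this vector. Projective maps preserve the stated properties of the drawing. Now $v$ too is a positive convex combination of its neighbors $X\cup Y$ in $L$.

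Second, keep $J$ fixed and perturb the weights of $v$ and of the pocket vertices. The pockets remain drawn in their triangles, and $\psi'$ keeps its properties. In $K$ there are four paths from $h$ to $J$, disjoint except at $h$. So in $L$, the vertex $v$ and three vertices of $X$ are joined to $J$ by disjoint paths. The same holds for $Y$. By (5.1), after restoring $v$ to the origin, we may assume that $X$ and $Y$ each span $\mathbb R^3$.

Third, in case (4.5)(b), move $t$ away from $v$ along its ray until it is just beyond the segment $at'$, which is not an edge of $L$. Carry $F_0\setminus\{t\}$ along by projective maps of the triangle $vat$ that preserve every ray from $v$. This is an isotopy of $L$. Tilting the plane that exposes $at'$ shows that $T$ is now exposed. In the other cases $T=T'$ is exposed already.

Call the resulting embedding $\psi_0$. Split a positive linear dependence among $X\cup Y$ into a sum over $X$ and a sum over $Y$. This shows that the interior of the cone on $X$ meets the negative of the interior of the cone on $Y$. Choose a generic unit vector $d$ in the intersection. Then $(*)$ holds.

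In $\psi_0$ every pocket vertex $w$, including $t$, satisfies
$$w=\sum c_{ww'}\,w',\qquad c_{ww'}>0, \tag{1}$$
where the sum is over its neighbors other than $v$. The matrix $(c_{ww'})$, restricted to pocket vertices, has spectral radius less than 1. Indeed, on a pocket with corners $v,p,q$, the linear function equal to 1 at $p$ and $q$ is a positive solution of (1), and the pocket is connected and adjacent to $p$. We deduce a *maximum principle*: for any linear functional $\ell$, every pocket vertex with $\ell>0$ is joined, through vertices with $\ell>0$, to such a vertex outside the pockets.

For $\ell\ne0$, let $U$ be the set of vertices of $L$ where $\ell>0$. If $\ell(q)>0$ and $\ell(p)\ge0$, then a pocket with corners $v,p,q$ lies in $U$, and can replace the edge $pq$ of $J$. Since $v$ is central in $K'$, this and the maximum principle give:

(2) *$U$ is non-null and connected in $L$, and is adjacent to every vertex of $J$ where $\ell=0$.*

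**Splitting $v$.** Keep $J$ fixed, and put $b$ at the origin and $h$ at $\varepsilon d$. For small $\varepsilon$ these vertices are in general position. Determine the pocket vertices by equations of the form (1), now summed over all their neighbors in $H$, with positive weights. Choose the weights so that those of (1) are recovered as $\varepsilon\to0$, and so that each pocket vertex other than $t$ is a positive convex combination of its neighbors in $K$. This is done by sharing its old weight on $v$ among its neighbors in $\{b,h\}$. The equation for $t$ is an affine one in which $b$ takes the remaining weight.

By (5.1) and the 4-connectivity of $K$, we can choose the weights so that all vertices are in general position. Call the result $\psi_\varepsilon$. As $\varepsilon\to0$, the pocket vertices tend to their positions in $\psi_0$, and the maximum principle continues to hold.

By (2) and (3.2), $\psi_\varepsilon$ is an embedding isotopic to $\phi$ for small $\varepsilon$. The clique $T$ remains exposed. If $|T|=3$, then $(A,B)$ gives the same $K_5$ as the restricted model in $\psi'$, and so is standard. Two properties remain.

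**The vertex $b$ is central.** Suppose that this fails along a sequence $\varepsilon_n\to0$, for the sides $\ell_n>0$, where the $\ell_n$ are unit functionals tending to $\ell$. Let $U$ be as in (2), and let $U_n$ be the set where $\ell_n>0$ in $\psi_{\varepsilon_n}$. For large $n$ we have $U\subseteq U_n$, and every vertex of $J$ with $\ell_n\ge0$ lies in $U$ or is adjacent to it.

If $\ell_n(h)\ge0$, then for large $n$ we have $\ell(d)\ge0$. So $X$ meets $U$ by $(*)$, and $h$ is adjacent to $U$. The maximum principle now shows that $U_n$ is connected.

If $\ell(d)>0$ then $h\in U_n$, and otherwise $Y$ meets $U$. Either way $b$ is adjacent to $U_n$. Finally, a pocket vertex with $\ell_n=0$ has at least three neighbors in $H$, not all on the plane, and its equation gives it a neighbor in $U_n$. This is a contradiction.

**The embedding is clean.** In $\psi_0$, let an edge meet the convex hull of a triangle $\tau$ of $L$ without having an end in $\tau$. Since $\psi'$ is clean and the pockets are plane drawings, the edge has an end inside that hull. The vertices inside are pocket vertices separated from the rest by $\tau$, so $v\in\tau$. None of them is $t$, which is exposed. Hence, for small $\varepsilon$, triangles of $K$ containing neither $b$ nor $h$ are not pierced. Nor are those containing both, since they converge to edges of $\psi_0$.

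Consider a triangle $xpq$, where $\{x,x'\}=\{b,h\}$. Let $F'$ be the set of vertices inside the triangle $vpq$ in $\psi_0$. In $\psi_\varepsilon$ they lie in the interior of the tetrahedron $bhpq$, so their edges do not pierce $xpq$. Thus an edge that pierces $xpq$ for arbitrarily small $\varepsilon$ has the form $x'y$, with $y\notin F'\cup\{p,q\}$.

Passing to the limit, $y$ lies in the cone spanned by $p$, $q$ and the direction $\pm d$ of $x-x'$. It does not lie in the cone spanned by $p$ and $q$, since $\psi_0$ is an embedding. So $y$ is strictly on the side of the plane $vpq$ to which $x-x'$ points. By $(*)$, the vertex $x'$ has a neighbor $y'$ strictly on the other side, and $x'y'$ does not pierce the triangle.

There is a path from $y$ to $y'$ in $L-\{v,p,q\}$. To see this, let $p_0,q_0$ be $p,q$ if both lie in $J$, and otherwise the corners other than $v$ of the pocket containing $p$ or $q$. The graph $J-\{p_0,q_0\}$ is connected. Its edges missing from $L$ can be replaced by paths through pockets, and every pocket off the plane $vp_0q_0$ is attached to it.

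This path and $x'$ form a circuit that is disjoint from $xpq$ and crosses its convex hull exactly once. The two circuits are linked, contradicting flatness. ∎

## 6. Main theorem

We prove (1.3) in the following stronger form.

**(6.1)** *Let $\phi$ be a flat embedding of a simple graph $G$, and let $T$ be a clique with at most two vertices. Then $\phi$ is isotopic to a clean linear embedding in which $T$ is exposed.*

*Proof.* We use induction on $|V(G)|$. Suppose first that $G$ has no cut of size at most three. If $G$ is planar, realize it as a simplex or as the graph of a convex polytope, and perturb. Every triangle is a face, and (2.2)(ii) applies. If $G$ is nonplanar, extend $T$ to an edge and use (5.2) and (2.2)(iii), reflecting if necessary. The ends of an exposed edge are exposed.

Otherwise let $Z$ be a minimum cut, so that all components of $G-Z$ are full. If $|Z|\le2$, let $C_1$ be a component disjoint from $T$, let $C_0$ be the union of the others, and put $k=1$. If $|Z|=3$, choose $Z$ and a component $C_0$ with $T\subseteq C_0\cup Z$ so that $C_0$ is largest, and let $C_1,\dots,C_k$ be the other components. By (2.3)(iii) we may add edges to make $Z$ a clique. Put $G_i=G[C_i\cup Z]$. By induction, assume that $\phi|G_0$ is clean and linear, with $T$ exposed.

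Choose a generic point $c$ near the barycenter of $Z$, or anywhere off the graph if $Z$ is empty, strictly on the side of the exposing plane that contains the other vertices. We can arrange that the simplex spanned by $Z$ and $c$ meets the edges of $G_0$, and the convex hulls of its triangles, only within the convex hull of $Z$. If $|Z|\le2$, put $c_1=c$. If $|Z|=3$, put $c_1,\dots,c_k$ on the segment from the barycenter to $c$, in the order prescribed by (2.5). Let $\Pi$ be a plane containing $Z$ and missing $c$.

We claim that, for $i\ge1$, the embedding $\phi|G_i$ is isotopic to a clean linear embedding with $Z$ in its given position and $C_i$ strictly on the same side of $\Pi$ as $c$. If $|Z|\le2$, this follows by induction and an orientation-preserving affine map.

Let $|Z|=3$. A cut of $G_i$ of size at most three would be a cut of $G$ contradicting the choice of $C_0$, so there is none. If $G_i$ is planar, use a polytope with facet $Z$. If it is nonplanar, (4.1) provides a model $(A,B)$ on $Z$: the two sets are adjacent to all of $Z$ by 4-connectivity, and to each other because $C_i$ is connected. Apply (5.2) once to $(A,B)$ and once to $(B,A)$, and move both embeddings affinely into the required position. They induce nonisotopic embeddings of $K_5$. By (2.2)(iii), one of them is isotopic to $\phi|G_i$. This proves the claim.

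Take barycentric coordinates with respect to three points of $\Pi$ and $c_i$. Multiply the last coordinate by a large number, and renormalize. This projective map fixes $\Pi$ pointwise, and on the half-space containing $c_i$ it preserves segments and is isotopic to the identity. It moves all of $C_i$ as near to $c_i$ as we wish. The edges with an end in $C_i$ then lie in a ball around the straight star from $c_i$ to $Z$. By (2.5), the union of these embeddings of $G_0,\dots,G_k$ is isotopic to $\phi$, and $T$ is still exposed.

Each triangle meeting $C_i$ lies near the simplex spanned by $c_i$ and its own vertices in $Z$. Each edge meeting $C_i$ lies near $c_i$ or near a segment from $c_i$ to $Z$. By the choice of the points $c_i$, a triangle and an edge from different graphs $G_i$ therefore meet only if they share a vertex. Within each $G_i$ the same holds by cleanness. A final perturbation into general position completes the proof. ∎

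The proof gives no useful bound on the size of the coordinates. It also leaves open the question of Schrijver and Sevenster [14], whether the nullspace representation given by a corank-4 Colin de Verdière matrix of a 4-connected linklessly embeddable graph is always a flat embedding in $S^3$.

## References

1. M. Alexa, *Tutte embeddings of tetrahedral meshes*, arXiv:2212.00452.
2. T. Böhme, *On spatial representations of graphs*, Contemporary Methods in Graph Theory, Bibliographisches Inst., Mannheim, 1990, 151–167.
3. B. Farb and D. Margalit, *A primer on mapping class groups*, Princeton Univ. Press, 2012, §1.2.
4. H. van der Holst, *A short proof of the planarity characterization of Colin de Verdière*, J. Combin. Theory Ser. B **65** (1995), 269–272.
5. N. Linial, L. Lovász and A. Wigderson, *Rubber bands, convex embeddings and graph connectivity*, Combinatorica **8** (1988), 91–102.
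6. L. Lovász and A. Schrijver, *A Borsuk theorem for antipodal links and a spectral characterization of linklessly embeddable graphs*, Proc. Amer. Math. Soc. **126** (1998), 1275–1285.
7. W. K. Mason, *Homeomorphic continuous curves in 2-space are isotopic in 3-space*, Trans. Amer. Math. Soc. **142** (1969), 269–290.
8. J. Matoušek, M. Tancer and U. Wagner, *Hardness of embedding simplicial complexes in $\mathbb R^d$*, arXiv:0807.0336, Corollary 6.2.
9. R. Naimi, *A gap in Stanfield's proof of Sachs' linear linkless embedding conjecture*, arXiv:2603.10066.
10. N. Robertson and P. D. Seymour, *Graph minors. IX. Disjoint crossed paths*, J. Combin. Theory Ser. B **49** (1990), 40–77.
11. N. Robertson, P. D. Seymour and R. Thomas, *Linkless embeddings of graphs in 3-space*, Bull. Amer. Math. Soc. **28** (1993), 84–89.
12. N. Robertson, P. D. Seymour and R. Thomas, *Sachs' linkless embedding conjecture*, J. Combin. Theory Ser. B **64** (1995), 185–227.
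13. H. Sachs, *On a spatial analogue of Kuratowski's theorem on planar graphs—an open problem*, Lecture Notes in Math. 1018, Springer, 1983, 230–241.
14. A. Schrijver and B. Sevenster, *The strong Arnold property for 4-connected flat graphs*, arXiv:1512.03200.
15. L. Stanfield, *Linear linkless embeddings: proof of a conjecture by Sachs*, Algebr. Geom. Topol. **25** (2025), 4585–4598.
16. W. T. Tutte, *How to draw a graph*, Proc. London Math. Soc. **13** (1963), 743–767.
17. K. Wolcott, *The knotting of theta curves and other graphs in $S^3$*, Geometry and Topology (Athens, Ga., 1985), Dekker, 1987, 325–346.
18. Y.-Q. Wu, *On planarity of graphs in 3-manifolds*, Comment. Math. Helv. **67** (1992), 635–647.
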